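\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\F{\mathbb{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Non-concentration of Hecke eigenfunctions]{Non-concentration of Hecke eigenfunctions\\ on spheres and compact quotients}
\author{Claude}
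\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an $L^2$-normalized spherical harmonic of degree $k$ on $S^{d-1}$, $d\geq 3$, that is an eigenfunction of the Hecke operators of a positive definite lattice. We prove $\|F\|_\infty\ll k^{(d-2)/2-1/(6d^2)}$. A power saving was previously known for $d=3$ and $d=4$.

More generally, we show that on a compact arithmetic quotient a Hecke eigenfunction with Satake parameters of Arthur type has mass $O(\eps^\delta)$ within distance $\eps$ of any algebraic hypersurface of bounded degree, however large its stabilizer. This gives a power saving for sup-norms in all weights on the homogeneous spaces of definite odd orthogonal groups with isotropy of positive dimension.
\end{abstract}

\maketitle

\section{Introduction}

How strongly can an eigenfunction of the Laplacian concentrate near a point or a submanifold? The round sphere $S^{d-1}$ is the standard example in which concentration is as strong as possible. An $L^2$-normalized spherical harmonic $F$ of degree $k\geq1$ satisfies Sogge's bounds \cite{So}
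\begin{equation}\label{sogge}
\|F\|_q\ll k^{\sigma(q)},\qquad
\sigma(q)=\begin{cases}\frac{d-2}{2}\big(\frac12-\frac1q\big),&2\leq q\leq q_c:=\frac{2d}{d-2},\\[2pt]
(d-1)\big(\frac12-\frac1q\big)-\frac12,& q_c\leq q\leq\infty,\end{cases}
\end{equation}
and each of them is attained, by a zonal harmonic or by a harmonic concentrated along a great circle.

A rational structure on the sphere provides Hecke operators and hence distinguished bases of the eigenspaces, which one expects to be much more evenly spread. Adapting the amplification method of Iwaniec and Sarnak \cite{IS}, VanderKam \cite{VdK} improved the case $q=\infty$ of \eqref{sogge} by a power of $k$ for Hecke eigenfunctions on $S^2$. Blomer and Michel \cite{BMi} treated $S^2$ and $S^3$ over totally real fields. For spaces of non-compact type there are power savings in higher rank \cite{BP,BMa,Ma}, the most general being Marshall's theorem for a large class of quasi-split groups.

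The methods that apply to general groups require the subgroup preserving the place of concentration to be small. Roughly speaking, an orbit of this subgroup should contain at most the square root of the number of points of a Hecke correspondence. The stabilizer $\SO(d-1)$ of a point on the sphere retains about $p^{d-3}$ of the $p^{d-2}$ Kneser neighbours at a prime $p$, so the condition fails for $d\geq5$. The same condition limits the work on scarring that began with \cite{RS,BL,SV}. Shem-Tov and Silberman \cite{SS} exclude concentration near subvarieties with small stabilizers. The only result for a large stabilizer that we know is due to de Faveri and Shem-Tov \cite{dFS}, and concerns $\SO(1,3)\subseteq\SO(1,4)$ and a particular family of lifts.

In this paper we construct an amplifier that does not depend on the size of the stabilizer. We state the result for spheres first. Let $\cL_0$ be a positive definite integral lattice of rank $d$, let $G$ be its special orthogonal group, and let $K_f\subseteq G(\A_f)$ be its stabilizer. Then
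\[
Y=G(\Q)\backslash G(\A)/\SO(d-1)K_f
\]
is a finite union of quotients of $S^{d-1}$ by finite groups, one for each proper class in the genus of $\cL_0$.

\begin{theorem}\label{thm1}
Let $d\geq3$, and let $F$ be an $L^2$-normalized Hecke eigenform on $Y$ whose components are spherical harmonics of degree $k\geq1$. Then
\[
\|F\|_\infty\ll_{\cL_0} k^{\frac{d-2}{2}-\frac1{6d^2}}.
\]
If $q>q_c$, or if $d$ is odd and $2<q<q_c$, then $\|F\|_q\ll_{\cL_0,q}k^{\sigma(q)-\delta}$ for some $\delta>0$ independent of $F$.
\end{theorem}

Now let $G$ be a connected semisimple group over $\Q$, let $K_f=\prod_pK_p$ be a compact open subgroup of $G(\A_f)$, and put $X=G(\Q)\backslash G(\A)/K_f$. We say that a Hecke eigenform on $X$ is \emph{of Arthur type} if its Satake parameters have the shape predicted by Arthur's conjectures; see Section~\ref{sec2} for the definition.

\begin{theorem}\label{thm2}
Suppose that $G$ is $\Q$-simple and $G(\R)$ is compact. Let $M\subseteq G(\R)$ be a closed subgroup whose Lie algebra has non-zero projection to every simple factor. There is $\delta>0$ with the following property. If $F$ is an $L^2$-normalized Hecke eigenform of Arthur type on $X/M$ that generates an irreducible representation $V_\lambda$ of $G(\R)$ of highest weight $\lambda$, then
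\[
\|F\|_\infty\ll_{X,M}(\dim V_\lambda)^{1/2}(1+\|\lambda\|)^{-\delta}.
\]
For the special orthogonal group of a positive definite rational quadratic space of odd dimension, every such eigenform is of Arthur type.
\end{theorem}

\begin{remarks}
\begin{enumerate}[(1)]
\item The trivial bound in Theorem~\ref{thm2} is $(\dim V_\lambda)^{1/2}$. No regularity is required of $\lambda$, and $G(\R)/M$ need not be symmetric. Some condition on $M$ is necessary, since every copy of $V_\lambda$ in $L^2(X)$ contains a unit vector of sup-norm $\gg(\dim V_\lambda)^{1/2}$.
\item For even $d$, Theorem~\ref{thm1} uses no information on Hecke eigenvalues. For odd $d$, and in the last sentence of Theorem~\ref{thm2}, we use Arthur's classification \cite{Ar}. This depends on the twisted weighted fundamental lemma, for which see \cite{HD}.
\item For a general group, the Arthur type condition is a hypothesis that we do not know how to remove. We also leave open the exponent $q=q_c$ in Theorem~\ref{thm1}, and the range $2<q<q_c$ for even $d$.
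\end{enumerate}
\end{remarks}

Let us outline the argument. An amplifier is usually built from bi-$K_p$-invariant operators, and such an operator cannot stay away from a given subgroup. We give up this invariance. The averages of $F$ over successive shells of a cone in the building satisfy a linear recurrence, given by a Hecke polynomial. Such recurrences are familiar from the theory of Euler systems (see \cite{Bo}). Read backwards, the recurrence expresses the value of $F$ at the apex through its values further out, and we are free to choose the directions of the cones. We take those along which a vector fixed by the subgroup grows as fast as possible, a choice in the spirit of Kempf's theory of instability \cite{Ke}. The coefficients in the resulting identity have bounded $\ell^2$-norm, and the subgroup produces only boundedly many coincidences among its points.

Theorem~\ref{thm2} and the last part of Theorem~\ref{thm1} are deduced from the following non-concentration estimate, which makes no assumption at the archimedean place. Fix an embedding $G\subseteq\SL_n$. Let $\R[G]_{\leq D}$ be the space of functions on $G(\R)$ given by real polynomials of degree at most $D$ in the matrix entries, with a fixed Euclidean norm.

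\begin{theorem}\label{thm3}
Suppose that $G$ is $\Q$-simple and anisotropic over $\Q$. Let $D\geq1$ and let $\Omega\subseteq G(\R)$ be compact. There is $\delta>0$ such that
\[
\int_{\{g\in\Omega\,:\,|f(g)|\leq\eps\|f\|\}}|F(g)|^2\,dg\ll_{X,\Omega,D}\eps^\delta
\]
for all $\eps>0$, all non-zero $f\in\R[G]_{\leq D}$ and all $L^2$-normalized Hecke eigenforms $F$ of Arthur type on $X$.
\end{theorem}

In particular, a weak limit of the measures $|F|^2dg$ gives no mass to any proper real algebraic subset of $G(\R)$.

\section{Eigenforms and Arthur parameters}\label{sec2}

Implied constants may depend on $G$, $K_f$ and the other fixed data, but never on $F$ or on a prime $p$. We give $K_f$ volume $1$, and likewise $G(\R)$ if it is compact. Fix $p_0$ such that for $p>p_0$ the closure of $G$ in $\SL_n$ over $\Z_p$ is reductive, with group of integral points $K_p$. We shall enlarge $p_0$ a finite number of times. A prime $p$ is \emph{good} if $p>p_0$ and $G$ is split over $\Q_p$. By Chebotarev's theorem there are $\asymp L/\log L$ good primes in $[L,2L]$ for large $L$.

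A \emph{Hecke eigenform} is a function $F\in L^2(X)$ that is an eigenfunction of the spherical Hecke algebra at each good prime $p$. It generates an irreducible unitary unramified representation of $G(\Q_p)$, whose Satake parameter we denote by $\alpha_p\in\widehat G$. We say that $F$ is \emph{of Arthur type} if for all good $p$
\[
\alpha_p=s\cdot\phi\big(\mathrm{diag}(p^{1/2},p^{-1/2})\big),
\]
where $\phi\colon\SL_2(\C)\to\widehat G$ is an algebraic homomorphism and $s$ lies in a compact subgroup of its centralizer. Tempered forms correspond to trivial $\phi$.

We may assume that the finitely many classes in $G(\Q)\backslash G(\A_f)/K_f$ have representatives $b$ with $b_p=1$ for $p>p_0$. Then $g\mapsto F(gb)$ is an eigenform of level $bK_fb^{-1}$ with the same eigenvalues. It therefore suffices to prove our bounds for the restriction of $F$ to $G(\R)$.

The two lemmas of this section are consequences of known results.

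\begin{lemma}\label{arthur}
Let $G$ be the special orthogonal group of a positive definite rational quadratic space of dimension $2r+1\geq3$, and let $F$ be a Hecke eigenform of weight $\lambda$. Then $F$ is of Arthur type. If $\lambda=(k,0,\ldots,0)$ with $k\geq1$, then $\alpha_p\in\mathrm{Sp}_{2r}(\C)$ has an eigenvalue of modulus $1$ for every good $p$.
\end{lemma}

\begin{proof}
By Arthur's classification, extended to all definite orthogonal groups over $\Q$ by Ta\"ibi \cite[Appendix]{Ch}, the form $F$ has a parameter $\boxplus_i\,\pi_i[d_i]$. Here $\pi_i$ is a self-dual cuspidal representation of some $\GL_{n_i}(\A)$, and $[d_i]$ is the irreducible representation of $\SL_2$ of dimension $d_i$. Each $\pi_i[d_i]$ is of symplectic type, and the parameter gives the Satake parameters and the infinitesimal character of $F$.

The eigenvalues $\pm(\lambda_j+r-j+\frac12)$ of the infinitesimal character are distinct half-integers. Hence each $\pi_i$ is regular algebraic up to a twist, and so it is tempered at its unramified primes \cite{Sh,Cl,Ca}. This is the first claim. For $\lambda=(k,0,\ldots,0)$ the largest eigenvalue differs from all the others by at least $2$. It therefore belongs to a summand with $d_i=1$, which gives the second claim.
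\end{proof}

Let $p$ be good, write $K=K_p$, and regard $G$ as a Chevalley group over $\Z_p$. Let $T$ be a split maximal torus, let $N$ and $\overline N$ be the unipotent radicals of opposite Borel subgroups containing it, and let $2\varrho$ be the sum of the roots in $N$. We write $N_1$ for the kernel of $N(\Z_p)\to N(\F_p)$. Let $I=N_1T(\Z_p)\overline N(\Z_p)$, an Iwahori subgroup, and let $e_I$ denote averaging over $I$. For a dominant cocharacter $\mu$ put $t=\mu(p)$ and $\Delta=p^{\langle2\varrho,\mu\rangle}$. In the extended affine Weyl group $t^j$ has length $|j|\langle2\varrho,\mu\rangle$, so that
\begin{equation}\label{powers}
(e_I\,t^{\pm1}e_I)^j=e_I\,t^{\pm j}e_I\qquad(j\geq1).
\end{equation}

\begin{lemma}\label{IM}
Let $\pi$ be an irreducible unramified representation of $G(\Q_p)$ whose Satake parameter is of Arthur type. Then $\dim\pi^I$ is at most the order of the Weyl group, and all eigenvalues of $\Delta^{1/2}e_I\pi(t)$ on $\pi^I$ have modulus at least $1$.
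\end{lemma}

\begin{proof}
The first statement holds because $\pi$ is a subquotient of an unramified principal series. With the usual generators $T_w$ of the Iwahori--Hecke algebra, the operator in question is $\Delta^{-1/2}T_t$. Twisting by the Iwahori--Matsumoto involution $T_w\mapsto(-p)^{\ell(w)}T_{w^{-1}}^{-1}$ turns the spherical module with a parameter of Arthur type into a tempered module. This follows from the classification of Kazhdan and Lusztig \cite{KL}; see \cite{BM1,BM2}, and \cite{Re} for groups that are not adjoint.

In a tempered representation the matrix coefficients at $t^{-j}$ are $O(\Delta^{-j/2}j^{O(1)})$ as $j\to\infty$. By \eqref{powers}, the eigenvalues of $\Delta^{-1/2}T_{t^{-1}}$ on a tempered module therefore have modulus at most $1$. The involution sends $\Delta^{-1/2}T_t$ to plus or minus the inverse of this element.
\end{proof}

\section{Hecke relations avoiding a subgroup}\label{sec3}

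Let $p$ be good and let $o$ be the identity coset in $G(\Q_p)/K_p$. Let $F$ be a Hecke eigenform and $\Lambda$ a subgroup of $G(\Q_p)$. A \emph{relation for $F$ at $p$ avoiding $\Lambda$} consists of a finite set $S_p\subseteq G(\Q_p)/K_p$ with $o\notin S_p$, and complex numbers $c(y)$ for $y\in S_p$, such that:
\begin{enumerate}[(R1)]
\item $F(g)=\sum_{y\in S_p}c(y)F(gy)$ for $g\in G(\A)$;
\item $\sum_{y\in S_p}|c(y)|^2\ll1$, and the matrices in $S_p$ have denominators $p^{O(1)}$;
\item if $h\in\Lambda$ and $hy=y'$ for some $y,y'\in S_p\cup\{o\}$, then $h\in K_p$.
\end{enumerate}

\begin{prop}\label{relation}
Fix a representation $V$ of $G$ over $\Q$, and let $p_0$ be large in terms of $V$. Let $p$ be good, and let $w\in V(\Q_p)$ be a vector that is not fixed by $G$. Then every Hecke eigenform of Arthur type has a relation at $p$ avoiding the stabilizer of $w$. The implied constants do not depend on $w$.
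\end{prop}

We begin with some reductions. Over $\Q_p$ the representation $V$ is a sum of absolutely irreducible ones, with highest weights in a finite list. Projecting $w$ to a summand can only enlarge its stabilizer. So we may assume that $w\neq0$ and that $V$ is irreducible over $\Q_p$ of highest weight $\omega\neq0$.

Let $v_\omega$ be a highest weight vector and let $P$ be the parabolic subgroup stabilizing its line. Let $\overline R$ be the unipotent radical of the opposite parabolic subgroup, and $\overline{\mathfrak r}$ its Lie algebra. Choose a dominant cocharacter $\mu$, depending only on $\omega$, that is orthogonal precisely to the roots of the Levi factor of $P$. Put $a=\langle\omega,\mu\rangle>0$, and define $t$ and $\Delta$ as in Section~\ref{sec2}. Grade $V=\bigoplus_{m\geq0}V_m$ so that $t$ acts on $V_m$ by $p^{a-m}$. Then $V_0=\Q_pv_\omega$, and there is a compatible grading $\overline{\mathfrak r}=\bigoplus_{m\geq1}\overline{\mathfrak r}_m$.

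Let $V(\Z_p)$ be the Chevalley lattice generated by $v_\omega$, and let $\|\cdot\|_p$ be the associated norm. For large $p_0$ we have the following:
\begin{itemize}
\item the reduction $V(\F_p)$ is absolutely irreducible;
\item $Z\mapsto Zv_\omega$ is injective on $\overline{\mathfrak r}(\F_p)$, and the line $\F_pv_\omega$ has stabilizer $P(\F_p)$;
\item the exponential map identifies $\overline{\mathfrak r}(\Z_p)$ with $\overline R(\Z_p)$.
\end{itemize}
Call $u\in V(\Z_p)$ \emph{generic} if its component in $V_0$ is a unit multiple of $v_\omega$. Scale $w$ so that $\|w\|_p=1$, and put
\[
K^*=\{k\in K:k^{-1}w\text{ is generic}\}.
\]
This set is defined by a condition modulo $p$, so $K^*N_1=K^*$. By irreducibility, the $v_\omega$-coordinate of $k^{-1}w$ modulo $p$ is a non-zero polynomial function of bounded degree on $G$ over $\F_p$. It has $O(p^{\dim G-1})$ zeros in $G(\F_p)$. Hence $\vol K^*\geq1/2$ if $p_0$ is large.

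\begin{lemma}\label{rigid}
Let $S_\infty=\{kt^jK:k\in K^*,\ j\geq1\}$. If $h\in G(\Q_p)$ fixes $w$ and $hy=y'$ with $y,y'\in S_\infty\cup\{o\}$, then $h\in K$.
\end{lemma}

\begin{proof}
If $u$ is generic and $j\geq1$, then
\begin{equation}\label{top}
p^{ja}t^{-j}u\in\Z_p^\times v_\omega+pV(\Z_p).
\end{equation}
The function $y\mapsto\|y^{-1}w\|_p$ is invariant under $h$. It equals $1$ at $o$, and $p^{ja}$ at $kt^jK$ for $k\in K^*$. So either $y=y'=o$, in which case we are done, or
\[
hkt^j=k't^j\kappa\qquad\text{with }k,k'\in K^*,\ \kappa\in K,\ j\geq1.
\]
The vectors $u=k^{-1}w$ and $u'=k'^{-1}w$ are generic, and $g=k'^{-1}hk=t^j\kappa t^{-j}$ sends $u$ to $u'$. We must show that $g\in K$.

Since $\kappa t^{-j}u=t^{-j}u'$, it follows from \eqref{top} that $\kappa$ lies in $P$ modulo $p$. Thus $\kappa=\bar rb$ with $\bar r\in\overline R(\Z_p)$ and $b\in P(\Z_p)$. Conjugation by $t$ fixes the Levi factor of $P$ and contracts its unipotent radical. Hence $t^jbt^{-j}$ lies in $P(\Z_p)$ and is congruent modulo $p$ to an element of the Levi factor, so it preserves generic vectors. Consequently $\bar r_1=t^j\bar rt^{-j}\in\overline R(\Q_p)$ sends a generic vector $u''$ into $V(\Z_p)$.

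Suppose that $\bar r_1$ is not integral. Removing integral factors from the right, one degree at a time, we can write
\[
\bar r_1=\exp(Z_m+Z_{m+1}+\cdots)\,\bar r_2,
\]
where $\bar r_2\in\overline R(\Z_p)$, $Z_i\in\overline{\mathfrak r}_i$, and $Z_m$ is not integral. The vector $\bar r_2u''$ is generic. So the component of $\bar r_1u''$ in $V_m$ is the sum of an integral vector and a unit multiple of $Z_mv_\omega$. The latter is not integral, because $Z\mapsto Zv_\omega$ is injective modulo $p$. This contradiction shows that $\bar r_1$, and hence $g$, is integral.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{relation}]
Let $\pi$ be the representation generated by $F$, and let $\Theta=\Delta^{1/2}e_I\pi(t)$. Let $\chi_1,\ldots,\chi_J$ be the eigenvalues of $\Theta$ on $\pi^I$, with multiplicity. By the Cayley--Hamilton theorem, $\prod_i(1-\chi_i^{-1}\Theta)F=0$. Lemma~\ref{IM} therefore gives
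\[
F=\sum_{j=1}^Jb_j\Theta^jF,\qquad J\ll1,\quad b_j\ll1.
\]
We have $t^{-j}T(\Z_p)\overline N(\Z_p)t^j\subseteq K$, so \eqref{powers} shows that
\[
\Theta^jF=\Delta^{j/2}\int_{N_1}\pi(nt^j)F\,dn,
\]
where $dn$ is the probability measure. Apply $\pi(k)$, which fixes $F$, and average over $k\in K^*$. As $K^*N_1=K^*$, we obtain
\[
F=\sum_{j=1}^J\frac{b_j\Delta^{j/2}}{\vol K^*}\int_{K^*}\pi(kt^j)F\,dk.
\]
This is (R1) with $S_p=\{kt^jK:k\in K^*,\ 1\leq j\leq J\}$.

The set $Kt^jK/K$ has at least $\Delta^j$ elements. The normalized integral over $K^*$ is thus an average with respect to a probability measure on this set whose weights are at most $2\Delta^{-j}$. Hence $\sum_y|c(y)|^2\leq2\sum_j|b_j|^2\ll1$. The weights of $\mu$ on $\Z_p^n$ are bounded, which gives the rest of (R2). Finally, (R3) follows from Lemma~\ref{rigid}.
\end{proof}

\section{Neighbours of quadratic lattices}\label{sec4}

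For the stabilizer of a point on the sphere there are further identities, and much less information on the Satake parameters is needed. In this section $G$ and $K_f$ are as in Theorem~\ref{thm1}, $r=\lfloor d/2\rfloor$, and $(\cdot,\cdot)$ is the bilinear form. We take $p_0\geq4r$ so large that $\cL_0\otimes\Z_p$ is self-dual for $p>p_0$. Throughout the section we write $\cL_0$ for this local lattice. Then $G(\Q_p)/K_p$ is the set $\mathcal B$ of self-dual lattices in $\cL_0\otimes\Q_p$.

\begin{prop}\label{lattice}
Let $p$ be good and let $x\in\cL_0$ satisfy $(x,x)\in\Z_p^\times$. Let $F$ be a Hecke eigenform. If $d$ is odd, assume that $\alpha_p$ has an eigenvalue of modulus $1$. Then $F$ has a relation at $p$ avoiding $\{h:hx=\pm x\}$. Moreover $\#S_p\ll p^{d(d-2)}$, and $p^d\cL_0\subseteq\cL\subseteq p^{-d}\cL_0$ for $\cL\in S_p$.
\end{prop}

We use the unramified computation of the doubling method \cite{GPR,MS} in the following form. Take a quadratic space of dimension $m$ over $\Q_p$, $p$ odd, that contains a self-dual lattice. Let $T_i$ be the operator that sums a function on self-dual lattices over all $\cL'$ with $[\cL:\cL\cap\cL']=p^i$. Let $E_i$ be the Hecke operator whose eigenvalue is the trace of the Satake parameter on the $i$-th exterior power of the standard representation of the $L$-group. This representation has dimension $e=2\lfloor m/2\rfloor$, and $E_{e-i}=\pm E_i$. Then
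\begin{equation}\label{doubling}
\Big(\sum_{i=0}^{e}(-p^{m/2-1}\tau)^iE_i\Big)\Big(\sum_{i\geq0}T_i\tau^i\Big)=\prod_{i=0}^{\lfloor m/2\rfloor-1}(1-p^{2i}\tau^2).
\end{equation}
The comparison of this formula for a space and a hyperplane, with which the following proof begins, is the method of Murase and Sugano \cite{MS}.

\begin{proof}[Proof of Proposition~\ref{lattice}]
Let $\mathcal B'\subseteq\mathcal B$ be the set of lattices containing $x$. We identify it with the set of self-dual lattices in $x^\perp$. For $\cL\in\mathcal B$ let $j(\cL)\geq0$ be minimal with $p^{j(\cL)}x\in\cL$, and put
\[
\cL^\flat=\{v\in\cL:(v,x)\in\Z_p\}+\Z_px.
\]
This lattice is integral, and the first summand has index $p^{j(\cL)}$ in both $\cL$ and $\cL^\flat$. Hence $\cL^\flat\in\mathcal B'$. For $\cL'\in\mathcal B'$ we have $\cL'\cap\cL^\flat=(\cL'\cap\cL)+\Z_px$, so that
\begin{equation}\label{index}
[\cL':\cL'\cap\cL]=p^{j(\cL)}[\cL':\cL'\cap\cL^\flat].
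\end{equation}

We take $S_p=\{\cL:\cL^\flat=\cL_0,\ 1\leq j(\cL)\leq2r\}$. If $hx=\pm x$, then $(h\cL)^\flat=h\cL^\flat$, and this gives (R3). For $\cL\in S_p$ the group $\cL_0/(\cL_0\cap\cL)$ is cyclic of order $p^{j(\cL)}$. So the elements of $S_p$ with $j(\cL)=j$ belong to the double coset of the cocharacter $(j,0,\ldots,0)$, and their number is $O(p^{j(d-2)})$. This proves the last sentence of the proposition.

Fix $g\in G(\A)$ and regard $y\mapsto F(gy)$ as an eigenfunction $f$ on $\mathcal B$. Define functions on $\mathcal B'$ by
\[
A_j(\cL')=p^{-j(d-2)/2}\sum_{\cL^\flat=\cL',\ j(\cL)=j}f(\cL),
\]
so that $A_0=f|_{\mathcal B'}$. To obtain (R1) and (R2) it suffices to prove
\begin{equation}\label{goal}
A_0(\cL_0)=\sum_{j=1}^{2r}b_jA_j(\cL_0)
\end{equation}
with bounded coefficients $b_j$ that do not depend on $g$.

Put $z=p^{d/2-1}\tau$, and mark the operators of $x^\perp$ by a prime. By \eqref{index} we have, on $\mathcal B'$,
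\[
\sum_i\tau^iT_if=\Big(\sum_i\tau^iT'_i\Big)\Big(\sum_jA_jz^j\Big).
\]
The polynomial $\Psi(z)=\det(1-z\alpha_p)=\sum_{i=0}^{2r}\psi_iz^i$ satisfies $\psi_i=\psi_{2r-i}$. Define
\[
\sum_{i\geq0}s_iz^i=\begin{cases}\Psi(z)/(1-z^2),&d\text{ even},\\ \Psi(z),&d\text{ odd},\end{cases}
\qquad
e=\begin{cases}2r-2,&d\text{ even},\\ 2r,&d\text{ odd},\end{cases}
\]
and put $s_i=0$ for $i<0$. Inserting \eqref{doubling} with $m=d$ and $m=d-1$, we find
\[
\Big(\sum_is_iz^i\Big)\Big(\sum_jA_jz^j\Big)=\sum_{i=0}^e(-p^{-1/2}z)^iE'_iA_0.
\]
Since $E'_{e-i}=\pm E'_i$, comparing the coefficients of $z^i$ and $z^{e-i}$ gives
\begin{equation}\label{family}
\sum_{j=0}^{i}\big(s_{i-j}\mp p^{-(i-e/2)}s_{e-i-j}\big)A_j=0\qquad(e/2<i\leq2r).
\end{equation}

Let $s=\max_{e/2<i\leq2r}|s_i|$. We claim that $|s_i|\leq2rs$ for $0\leq i\leq2r$. If $d$ is odd, then $s_i=s_{2r-i}$, and evaluating $\Psi$ at a root of modulus $1$ gives $|s_r|\leq\sum_{i\neq r}|s_i|\leq2rs$. If $d$ is even, then $s_i=\psi_i+\psi_{i-2}+\cdots$. By the symmetry of the $\psi_i$, the sum $s_i+s_{2r-2-i}$ equals $s_{2r}$ or $s_{2r-1}$ according to the parity of $i$. This gives $|s_i|\leq2s$ for $i\leq r-1$, and the claim follows.

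In particular $s>0$, since $s_0=1$. In \eqref{family} choose $i$ with $|s_i|=s$. The coefficient of $A_0$ then has modulus at least $s(1-2r/p)\geq s/2$, and all other coefficients have modulus at most $4rs$. This proves \eqref{goal}.
\end{proof}

\section{Amplification}\label{sec5}

Let $\Lambda$ be a subgroup of $G(\Q)$, and let $\cP$ be a finite set of good primes at each of which $F$ has a relation avoiding $\Lambda$. We regard the sets $S_p$ as disjoint subsets of $G(\A_f)/K_f$ and write $S$ for their union. Then
\begin{equation}\label{amp}
\#\cP\cdot F(g)=\sum_{y\in S}c(y)F(gy),\qquad\sum_{y\in S}|c(y)|^2\ll\#\cP.
\end{equation}
The component of any $y\in S$ at $p\in\cP$ lies in $S_p\cup\{o\}$, and its other components are trivial. So (R3) implies that
\begin{equation}\label{noreturn}
\gamma\in\Lambda,\quad y,y'\in S,\quad\gamma y=y'\qquad\Longrightarrow\qquad\gamma\in K_f.
\end{equation}

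\subsection{Proof of Theorem~\ref{thm3}}
We use an induction on dimension as in \cite{SS}. To keep it uniform, we linearize and work with subspaces in place of subvarieties.

Let $W$ be the dual space of $\R[G]_{\leq D}$, and let $\xi(g)\in W$ be evaluation at $g$. There is a representation $\rho$ of $G$ on $W$, defined over $\Q$, with $\xi(\gamma g)=\rho(\gamma)\xi(g)$. The vectors $\xi(g)$ are non-zero and span $W$. For a subspace $U\subseteq W$ and $A\in\mathrm{End}(W)$ put
\[
E(U,\eps)=\{g\in\Omega:\dist(\xi(g),U)\leq\eps\},\qquad
|A|_U=\sup_{u\in U,\ \|u\|\leq1}\dist(Au,U).
\]
The domain of integration in Theorem~\ref{thm3} is $E(\ker f,\eps)$.

Let $\mathfrak g$ be the Lie algebra of $G$. We shall apply Proposition~\ref{relation} to $V=\bigoplus_m(\bigwedge^m\mathfrak g)^{\otimes2}$. Let $\cP$ be the set of good primes in $[L,2L]$, with $L$ large. By (R2) there is a constant $B$, independent of the vector $w$, such that every $\gamma\in G(\Q)$ with $\gamma S\cap S\neq\emptyset$ has common denominator at most $L^B$. Let $\cR$ be the set of all $\gamma\in G(\Q)\cap\Omega\Omega^{-1}$ with common denominator at most $L^B$. Clearly $\#\cR\leq L^{O(1)}$. The following result is proved in Section~\ref{sec6}.

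\begin{prop}\label{dioph}
There is a constant $C>0$ with the following property. Let $L$ be large, let $0<\eta\leq L^{-C}$, and let $U\neq W$ be a subspace with $E(U,\eta)\neq\emptyset$. Let $\Lambda$ be the group generated by $\{\gamma\in\cR:|\rho(\gamma)|_U\leq\eta\}$. Then either $\#\Lambda\ll1$, or $\Lambda$ fixes a vector $w\in V(\Q)$ that is not fixed by $G$.
\end{prop}

Write $\nu(E)=\int_E|F(g)|^2dg$, and note that $\nu(\Omega)\ll1$. We prove by induction on $m<\dim W$ that there is $\delta_m>0$ with
\begin{equation}\label{induct}
\nu(E(U,\eps))\ll\eps^{\delta_m}\qquad\text{whenever }\dim U=m.
\end{equation}
We may assume that $\eps$ is small. For $m=0$ the set $E(U,\eps)$ is then empty. Let $m\geq1$ and suppose that $E=E(U,\eps)$ is not empty. Put $\eta=\eps^{1/2}$ and $L=\eps^{-\theta}$, where $0<\theta\leq1/(2C)$ will be chosen below. Let $\cR_0=\{\gamma\in\cR:|\rho(\gamma)|_U\leq\eta\}$, and let $\Lambda$ be the group it generates.

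First let $\gamma\in\cR\setminus\cR_0$. The map $U\to W/U$ induced by $\rho(\gamma)$ has a singular value greater than $\eta$. Let $U'$ be the orthogonal complement in $U$ of a corresponding singular vector. Suppose that $g$ and $\gamma g$ both lie in $E$, and let $u$ be the orthogonal projection of $\xi(g)$ to $U$. Then $\dist(\rho(\gamma)u,U)\ll\eps$, and so $\dist(u,U')\ll\eps/\eta$. Thus $E\cap\gamma^{-1}E\subseteq E(U',O(\eps^{1/2}))$. Put
\[
E'=E\setminus\bigcup_{\gamma\in\cR\setminus\cR_0}\gamma^{-1}E.
\]
The induction hypothesis gives
\begin{equation}\label{transverse}
\nu(E\setminus E')\ll L^{O(1)}\eps^{\delta_{m-1}/2}.
\end{equation}

To bound $\nu(E')$, apply Proposition~\ref{relation} at each $p\in\cP$ to the vector $w$ given by Proposition~\ref{dioph}. If $\#\Lambda\ll1$, use instead any vector that is not fixed by $G$. By \eqref{amp}, the Cauchy--Schwarz inequality and unfolding,
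\[
\nu(E')\ll\frac1{\#\cP}\sum_{y\in S}\int_{E'}|F(gy)|^2dg=\frac1{\#\cP}\int_X|F(x)|^2\,\mathcal N(x)\,dx,
\]
where $\mathcal N(x)$ is the number of $\gamma\in G(\Q)$ with $\gamma x\in E'\times S$.

If $\mathcal N(x)\neq0$, we may represent $x$ by a point $(g,y)\in E'\times S$. Every $\gamma$ counted by $\mathcal N(x)$ then satisfies $\gamma g\in E'$ and $\gamma y\in S$. So it lies in $\cR$, and by the definition of $E'$ it lies in $\cR_0\subseteq\Lambda$. Either $\#\Lambda\ll1$, or \eqref{noreturn} places $\gamma$ in the fixed finite set $G(\Q)\cap(\Omega\Omega^{-1}\times K_f)$. In both cases $\mathcal N(x)\ll1$, and hence
\[
\nu(E')\ll L^{-1}\log L.
\]
Together with \eqref{transverse} this proves \eqref{induct}, provided that $\theta$ is small enough in terms of $\delta_{m-1}$. \qed

\subsection{Proof of Theorem~\ref{thm2}}
The last sentence of the theorem is contained in Lemma~\ref{arthur}. For the bound we may assume that $\lambda\neq0$. Fix an element $Z$ of the Lie algebra of $M$ with non-zero projection to each simple factor.

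Let $\pi$ denote right translation by $G(\R)$ on the space $V_\lambda\subseteq L^2(X)$ generated by $F$. All vectors in this space are Hecke eigenforms with the same eigenvalues. Let $v\in V_\lambda$ be a highest weight vector of norm $1$. Given $g_0\in G(\R)$, put
\[
\varphi(g)=(\dim V_\lambda)^{1/2}\langle\pi(g)v,\pi(g_0)F\rangle.
\]
By the Schur orthogonality relations, $\varphi$ has norm $1$ in $L^2(G(\R))$, and
\begin{equation}\label{schur}
F(g_0)=(\dim V_\lambda)^{1/2}\int_{G(\R)}\overline{\varphi(g)}\,v(g)\,dg.
\end{equation}

We show that $\varphi$ is concentrated near a hypersurface. Decompose
\[
\Ad(g^{-1}g_0)Z=H(g)+\sum_\beta y_\beta(g)Z_\beta
\]
into a Cartan component and root components, and define the real function $f$ by $\lambda(H(g))=if(g)$. It is a polynomial of bounded degree. The map $\lambda\mapsto f$ is linear, and it is injective because the adjoint orbit of $Z$ spans $\mathfrak g_\R$. Changing $g_0$ only translates $f$. Hence $\|f\|\asymp\|\lambda\|$, uniformly in $g_0$.

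Since $\Ad(g_0)Z$ annihilates $\pi(g_0)F$, the function $\varphi$ is left invariant under the one-parameter group generated by this element. Let $\partial_\beta$ denote the right derivative along $Z_\beta$. As $v$ is a highest weight vector, $\partial_\beta\varphi=0$ for $\beta>0$, and the invariance reads
\[
if\varphi=-\sum_{\beta>0}y_{-\beta}\,\partial_{-\beta}\varphi.
\]
Complex conjugation with respect to $\mathfrak g_\R$ exchanges opposite root spaces, so $\partial_{-\beta}\overline\varphi=0$ for $\beta>0$. Multiplying by $f\overline\varphi$ and integrating by parts, we get
\[
\int f^2|\varphi|^2\leq\sum_{\beta>0}\int|\partial_{-\beta}(y_{-\beta}f)|\,|\varphi|^2\ll\|\lambda\|.
\]

Let $\eps=\|\lambda\|^{-1/4}$ and $E=\{g:|f(g)|\leq\eps\|f\|\}$. The integral of $|\varphi|^2$ over the complement of $E$ is $O(\|\lambda\|^{-1/2})$. The integral of $|v|^2$ over $E$ is $O(\eps^\delta)$ by Theorem~\ref{thm3}. We split \eqref{schur} accordingly and apply the Cauchy--Schwarz inequality to each part, obtaining
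\[
F(g_0)\ll(\dim V_\lambda)^{1/2}\big(\|\lambda\|^{-\delta/8}+\|\lambda\|^{-1/4}\big).
\]
\qed

\subsection{Proof of Theorem~\ref{thm1}}
Here we combine the relations of Section~\ref{sec4} with a pre-trace inequality. As in the work of Blomer and Pohl \cite{BP}, we split the geometric side at a distance that is a large negative power of $L$, and we bound the distant terms by the decay of the spherical function and a trivial count. The close terms are governed by the next proposition, also proved in Section~\ref{sec6}. Matrices are written in a basis of $\cL_0$.

\begin{prop}\label{dioph2}
There is $c>0$ such that the following holds with $\eta=cL^{-2d^2}$. For every $x\in S^{d-1}$ there is a non-zero $x_0\in\cL_0$ with $(x_0,x_0)\leq L^{O(1)}$ and with this property: if $\gamma\in G(\Q)$ has common denominator at most $(2L)^{2d}$ and $\|\gamma x\mp x\|\leq\eta$, then $\gamma x_0=\pm x_0$.
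\end{prop}

We may assume that $k$ is large. Fix $x\in S^{d-1}$ and put $L=k^{1/(2d^2+2d+2)}$. Let $\cP$ be the set of good primes in $[L,2L]$ that do not divide $(x_0,x_0)$. Only $O(1)$ primes are excluded, so $\#\cP\asymp L/\log L$. By Proposition~\ref{lattice}, together with Lemma~\ref{arthur} if $d$ is odd, we have \eqref{amp} and \eqref{noreturn} for $\Lambda=\{\gamma\in G(\Q):\gamma x_0=\pm x_0\}$.

We view $F$ as a $G(\Q)$-invariant function on $S^{d-1}\times G(\A_f)/K_f$. Let $D_k\asymp k^{d-2}$ be the dimension of the space of spherical harmonics of degree $k$. Its reproducing kernel is $D_kC_k((x,x'))$, where $C_k$ is the Gegenbauer polynomial normalized by $C_k(1)=1$. By \cite[Chapter~VII]{Sz},
\begin{equation}\label{gegen}
C_k(\cos\vartheta)\ll(1+k|\sin\vartheta|)^{-(d-2)/2}.
\end{equation}
For $y\in S$ define
\[
\Phi_y(x',y')=D_k\sum_{\gamma\in G(\Q),\ \gamma y=y'}C_k((\gamma x,x')).
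\]
Unfolding gives $\langle F,\Phi_y\rangle=F(x,y)$ and $\langle\Phi_y,\Phi_{y'}\rangle=\Phi_y(x,y')$. Hence \eqref{amp} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{pretrace}
(\#\cP)^2|F(x,o)|^2\leq D_k\sum_{y,y'\in S}|c(y)c(y')|\sum_{\gamma y=y'}|C_k((\gamma x,x))|.
\end{equation}
By Proposition~\ref{lattice}, every $\gamma$ occurring here has common denominator at most $(2L)^{2d}$.

If $\|\gamma x\mp x\|\leq\eta$ for one of the signs, then $\gamma\in\Lambda$ by Proposition~\ref{dioph2}. By \eqref{noreturn} it lies in the finite group $G(\Q)\cap K_f$. These terms therefore contribute $\ll\sum_y|c(y)|^2\ll L$ to the triple sum in \eqref{pretrace}.

For the other terms we use \eqref{gegen}. The inner sum in \eqref{pretrace} has $O(1)$ terms, because finite subgroups of $\GL_d(\Q)$ have bounded order. Also $(\sum_y|c(y)|)^2\ll\#S\cdot\#\cP\ll L^{2+d(d-2)}$, and $k\eta\asymp L^{2d+2}$. So these terms contribute
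\[
\ll L^{2+d(d-2)}(k\eta)^{-(d-2)/2}\ll L^{4-d}\leq L.
\]
Altogether $|F(x,o)|^2\ll k^{d-2}L^{-1}(\log L)^2$. Since $4d^2+4d+4<6d^2$ for $d\geq3$, the sup-norm bound follows.

The exponent $\sigma(q)$ is linear in $1/q$ on each side of $q_c$. For $q>q_c$ the claim thus follows by interpolating the sup-norm bound with \eqref{sogge} at $q_c$.

Now let $d$ be odd. The tube $\mathcal T$ of radius $k^{-1/2}$ about a geodesic segment lies in a set $\{x:|(x,u)|\leq k^{-1/2}\}$ with $\|u\|=1$. Lemma~\ref{arthur} and Theorem~\ref{thm3} with $D=1$ give $\int_{\mathcal T}|F|^2\ll k^{-\delta/2}$, uniformly in $\mathcal T$. By the Kakeya--Nikodym estimate of Blair and Sogge \cite{BS}, for $q<q_c$ sufficiently close to $q_c$ there is $\kappa>0$ such that
\[
\|F\|_q\ll k^{\sigma(q)}\Big(\sup_{\mathcal T}\int_{\mathcal T}|F|^2\Big)^{\kappa}.
\]
This gives a power saving for such $q$, and interpolation with $L^2$ covers the whole range $2<q<q_c$. \qed

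\section{Diophantine lemmas}\label{sec6}

We now supply the proofs of Propositions~\ref{dioph} and~\ref{dioph2}. Both rest on the principle, used in this context in \cite{SV,Ma}, that rational matrices of small height which nearly satisfy a linear condition cannot span the whole space.

\begin{proof}[Proof of Proposition~\ref{dioph}]
We first show that $\Lambda$ is not Zariski dense in $G$. Suppose that it is. Then the real span of $\rho(\Lambda)$ is the algebra $\mathcal A$ spanned by $\rho(G(\R))$, which is defined over $\Q$. The inverse of a matrix is a polynomial in that matrix, so $\mathcal A$ is generated as a unital algebra by the $\rho(\gamma)$ with $\gamma\in\cR$ and $|\rho(\gamma)|_U\leq\eta$. The span of the products of length at most $\ell$ increases strictly with $\ell$ until it equals $\mathcal A$. Hence $\mathcal A$ has a basis $(A_i)$ consisting of products of length at most $(\dim W)^2$.

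The generators lie in a fixed compact set, and
\[
|AA'|_U\leq|A|_U\|A'\|+\|A\|\,|A'|_U.
\]
Therefore $\|A_i\|\ll1$ and $|A_i|_U\ll\eta$. The coordinates of the $A_i$ in a fixed rational basis of $\mathcal A$ are bounded rational numbers with common denominator at most $L^{O(1)}$. By Cramer's rule, every $A\in\mathcal A$ is a combination of the $A_i$ with coefficients $O(L^{C_1}\|A\|)$, for a constant $C_1$ independent of $C$. As $|\cdot|_U$ is a seminorm, we conclude that
\[
|A|_U\ll\eta L^{C_1}\|A\|\qquad(A\in\mathcal A).
\]
Fix $g_1,g_2,\ldots\in G(\R)$ such that the $\xi(g_i)$ form a basis of $W$, and let $g_0\in E(U,\eta)$. Then
\[
\dist(\xi(g_i),U)=\dist\big(\rho(g_ig_0^{-1})\xi(g_0),U\big)\ll\eta L^{C_1}.
\]
For $C=C_1+1$ and large $L$ this is impossible, since a fixed basis cannot lie arbitrarily close to a proper subspace.

Thus the Zariski closure $H$ of $\Lambda$ is a proper $\Q$-subgroup of $G$. If $H$ is finite, then $\Lambda$ is a finite subgroup of $\GL_n(\Q)$, and $\#\Lambda\ll1$ by Minkowski's theorem. Otherwise its Lie algebra $\mathfrak h$ has dimension $m$ with $0<m<\dim G$. Let $w_0$ be a rational generator of $\bigwedge^m\mathfrak h$. The group $H$ acts on $w_0$ by a character defined over $\Q$. Since $G$ is anisotropic, $H$ contains no non-trivial $\Q$-split torus, so this character has finite order. On $\Lambda$ it takes rational values, which must be $\pm1$. Hence $\Lambda$ fixes $w=w_0\otimes w_0$. If $G$ fixed $w$, then $\mathfrak h$ would be an ideal of $\mathfrak g$ defined over $\Q$, contrary to the assumption that $G$ is $\Q$-simple.
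\end{proof}

\begin{proof}[Proof of Proposition~\ref{dioph2}]
Consider the rows of all the matrices $\gamma\mp1$, where $\gamma$ and the sign are as in the statement. They are linear forms with bounded rational coefficients and denominator at most $(2L)^{2d}$, and each is $O(\eta)$ at $x$. The determinant of any $d$ of them is therefore $O(\eta)$. If it is non-zero, its absolute value is at least $(2L)^{-2d^2}$. So for small $c$ all these determinants vanish, and the rows have a non-zero common kernel. This kernel is defined by at most $d-1$ of the rows. After clearing denominators, Cramer's rule produces a non-zero integral vector $x_0$ in it whose coordinates are $O(L^{2d^2})$.
\end{proof}

\end{document}
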